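# Adapted coordinate systems exist in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Varchenko and Ikromov–Müller proved that a function of two variables has local coordinates in which its Newton distance is maximal. We prove this for every smooth function of finite type, and every nonzero analytic function, in any number of variables. We also extend to three variables the Ikromov–Müller criterion that coordinates are adapted to a function if and only if they are adapted to its principal part. This criterion fails in every dimension at least four.

## 1. Introduction

Let $f$ be a smooth real germ at $0\in\mathbb R^n$ with $f(0)=0$. Assume that $f$ is of *finite type*, that is, its Taylor series is nonzero. For a local coordinate system $y$ centred at $0$, let $\operatorname{supp}_y f\subset\mathbb N^n$ be the support of this series. The *Newton polyhedron* $\mathcal N(f;y)$ is the convex hull of $\operatorname{supp}_yf+\mathbb R^n_{\ge0}$. The *distance* and the *height* are
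$$d(f;y)=\min\{t:(t,\dots,t)\in\mathcal N(f;y)\},\qquad h(f)=\sup_y d(f;y).$$
The system $y$ is *adapted* to $f$ if $d(f;y)=h(f)$.

We omit $y$ from the notation when it is the given system $x$. The *principal face* is the smallest face of $\mathcal N(f)$ containing $(d(f),\dots,d(f))$. The *principal part* $f_p$ is the sum of the Taylor terms on this face. All these definitions also apply to formal power series.

### Known results

For $n=2$, Varchenko [V] proved that adapted coordinates exist for analytic functions without multiple components. Phong, Stein and Sturm [PSS] treated general analytic functions. Ikromov and Müller [IM, Theorems 4.2 and 5.1] proved existence for all analytic functions and all smooth functions of finite type, with coordinates of the form $(x_1,x_2-\psi(x_1))$. They also proved that $x$ is adapted to $f$ if and only if it is adapted to $f_p$, and that $h(f)\le h(f_p)$ [IM, Corollaries 4.3 and 5.2].

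For $n\ge3$, the existence results I know concern special classes:

- functions satisfying nondegeneracy conditions under which the given Newton distance determines the integrability index [V, G];
- convex functions ([S]; see also [IT, §2]);
- polynomials in three variables with identically vanishing Hessian determinant (Ikromov and Toshpulatov [IT], 2026).

It is often stated, for example in [IM, §2] and [IT, §2], that by an example of Varchenko adapted coordinates need not exist for $n\ge3$. This conflates two questions. Varchenko's example shows that the height need not determine the oscillation index. Nor need it determine the integrability index: $f=(x_1^2+x_2^2-x_3^2)^2$ has height $4/3$, while $|f|^{-\delta}$ is locally integrable only for $\delta<1/2$. So coordinates adapted in the stronger sense of [CGP], where the distance must compute that index, can fail to exist. These examples do not decide whether the supremum defining $h(f)$ is attained. We show that it always is.

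### New results

**Theorem A.** *Let $n\ge1$ and let $f$ be a smooth germ of finite type at $0\in\mathbb R^n$ with $f(0)=0$.*

1. *There are finitely many coordinate systems $y^{(1)},\dots,y^{(r)}$ such that, for every coordinate system $y$, the polyhedron $\mathcal N(f;y)$ contains one of the $\mathcal N(f;y^{(j)})$.*
2. *The height $h(f)$ is attained and is rational. After renumbering the $x_i$, there is an adapted coordinate system of the form*
$$x_1,\quad x_2-\psi_2(x_1),\quad\dots,\quad x_n-\psi_n(x_1,\dots,x_{n-1}).$$

*If $f$ is analytic, the $y^{(j)}$ and the $\psi_i$ can be chosen analytic. In particular, the analytic, smooth and formal heights coincide.*

For a weight $w\in\mathbb R^n_{\ge0}$, let $f_w$ be the sum of the terms $c_\alpha x^\alpha$ of $f$ of least $w$-degree $w\cdot\alpha$. A formal coordinate change $\Phi=(\Phi_1,\dots,\Phi_n)$ is *$w$-homogeneous* if every monomial of $\Phi_i$ has $w$-degree $w_i$.

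**Theorem B.** *Let $n=3$ and $0\ne w\in\mathbb Q^3_{\ge0}$. Then*
$$h(f)\le h(f_w)=\sup\{d(f_w\circ\Phi):\Phi\text{ is }w\text{-homogeneous}\}.$$

**Corollary C.** *Let $n=3$ and $d=d(f)$. Choose a nonzero rational weight $w$ whose minimum on $\mathcal N(f)$ is attained exactly on the principal face. The following are equivalent:*

1. *$x$ is adapted to $f$;*
2. *$x$ is adapted to $f_p$;*
3. *$(d,d,d)\in\mathcal N(f_p\circ\Phi)$ for every $w$-homogeneous $\Phi$.*

*If the principal face is a vertex, $x$ is adapted. If it is a compact edge, $x$ fails to be adapted exactly when $f_p$ is divisible by some $(x_i-cx_j^ax_k^b)^m$ with $\{i,j,k\}=\{1,2,3\}$, $c\in\mathbb R\setminus\{0\}$, $a+b\ge1$ and $m>d$.*

For any compact principal face, condition 3 concerns one polynomial and a finite-dimensional group of coordinate changes.

**Proposition D.** *For every $n\ge4$ there is a polynomial $f$ such that $x$ is adapted to $f_p$ but not to $f$, and $h(f)>h(f_p)$.*

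Theorem A follows from a compactness argument and Artin approximation. Most of the paper concerns Theorem B, which rests on a connectedness theorem for monomial valuations in three variables (Proposition 5).

## 2. Monomial valuations

Let $R=\mathbb R[[x_1,\dots,x_n]]$, with maximal ideal $\mathfrak m$. By Borel's lemma, every formal coordinate system is the Taylor series of a smooth one. We therefore work in $R$ unless stated otherwise.

For a coordinate system $y$ and a weight $w\ge0$, put $|w|=\sum w_i$ and
$$v_{y,w}(g)=\min\{w\cdot\alpha:\alpha\in\operatorname{supp}_yg\}.$$
We call $v_{y,w}$ a *monomial valuation*. The value of a valuation on an ideal or a vector space is its minimum on that set.

By Dickson's lemma, every subset of $\mathbb N^n$ has finitely many minimal elements. Hence $w\mapsto v_{y,w}(g)$ is a minimum of finitely many linear forms, and is continuous and concave. The same holds for ideals.

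**Lemma 1.** *Let $y,z$ be coordinate systems.*

- (a) *$d(f;y)=\max\{v_{y,w}(f):w\ge0,\ |w|=1\}$.*
- (b) *If a monomial valuation $\mu$ satisfies $\mu(y_i)\ge w_i$ for all $i$, then $\mu\ge v_{y,w}$.*
- (c) *If $\mu=v_{y,u}$, then after renumbering the pairs $(y_i,u_i)$ we have $u_i\ge\mu(z_i)$ for all $i$. In particular, $\mu$ determines its weights up to order.*
- (d) *If $v_{y,w}(z_i)\ge w_i$ for all $i$, then $v_{y,w}=v_{z,w}$.*

*Proof.* Part (a) is the supporting hyperplane theorem. Part (b) holds because $g$ lies in the ideal generated by finitely many of its monomials.

For (c), choose a nonzero term in the expansion of $\det(\partial z/\partial y)(0)$. After renumbering, $y_i$ occurs in $z_i$, so $\mu(z_i)\le u_i$. For the last assertion, apply this in both directions.

For (d), let $\varphi$ be the automorphism $y_i\mapsto z_i$, and let $I=\{g:v_{y,w}(g)\ge c\}$. Then $\varphi(I)=\{g:v_{z,w}(g)\ge c\}$, and this is contained in $I$ by (b). The ascending chain $\varphi^{-k}(I)$ stabilizes, so $\varphi(I)=I$. ∎

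## 3. Proof of Theorem A

We use two approximation theorems; see also the survey [R].

**Artin's theorem** [A]. Let $F(x,Y)$ be a convergent real power series. Every formal solution $Y(x)$ of $F=0$ with $Y(0)=0$ agrees modulo $\mathfrak m^2$ with a convergent solution.

**Strong approximation** (Pfister–Popescu [PP]). Let $F\in R[[Y]][Z]$, where $Y$ and $Z$ are finite sets of unknowns. There is an $N$ with the following property. If $\bar Y$ has entries in $\mathfrak m$, $\bar Z$ has entries in $R$, and $F(\bar Y,\bar Z)\in\mathfrak m^N$, then $F=0$ has a solution in $R$ congruent to $(\bar Y,\bar Z)$ modulo $\mathfrak m^2$.

Put $E(y)=\operatorname{supp}_yf+\mathbb N^n$.

**Lemma 2.** *For every sequence of coordinate systems $y^{(k)}$ there is a coordinate system $y$ with $E(y)\subset E(y^{(k)})$ for infinitely many $k$. If $f$ is analytic, $y$ can be chosen analytic.*

*Proof.* Pass to a subsequence along which the indicator functions of the sets $E(y^{(k)})$ converge pointwise, to the indicator function of a set $E$. Then $E+\mathbb N^n=E$, so $E=\bigcup_{j=1}^s(\alpha_j+\mathbb N^n)$ by Dickson's lemma. For large $k$ the set $E(y^{(k)})$ contains every $\alpha_j$, and hence contains $E$.

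Consider the equation
$$f(Y_1,\dots,Y_n)=\sum_{j=1}^s x^{\alpha_j}Z_j.\tag{1}$$
Write $x=\varphi_k(y^{(k)})$. Fix $N$. For large $k$, every $\alpha\in E(y^{(k)})$ with $|\alpha|<N$ lies in $E$. Thus $Y=\varphi_k(x)$, with a suitable $Z$, solves (1) modulo $\mathfrak m^N$.

By strong approximation, (1) has an exact solution in which $Y=\varphi(x)$ has the same linear part as some $\varphi_k$. So $\varphi$ is invertible. If $f$ is analytic, Artin's theorem, applied after subtracting the constant terms of the $Z_j$, lets us take $\varphi$ convergent. The coordinates defined by $x=\varphi(y)$ satisfy $E(y)\subset E$. ∎

*Proof of Theorem A.* By Dickson's lemma there are only countably many sets $E(y)$. List them as $E_1,E_2,\dots$, using only analytic $y$ if $f$ is analytic. If part 1 were false, then for each $k$ there would be a system $y^{(k)}$ such that $E(y^{(k)})$ contains none of $E_1,\dots,E_k$. This contradicts Lemma 2.

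It follows that $h(f)=\max_jd(f;y^{(j)})$. This number is rational because Newton polyhedra are rational polyhedra.

Now take a smooth (respectively analytic) adapted system $y$, and a weight $w$ with $|w|=1$ and $v_{y,w}(f)=h(f)$. Number the $y_i$ so that $w_1\le\dots\le w_n$. Number the $x_i$ so that all the minors $\partial(y_i,\dots,y_n)/\partial(x_i,\dots,x_n)$ are nonzero at $0$. This is possible by successive Laplace expansion of the Jacobian.

By the implicit function theorem, $\{y_i=\dots=y_n=0\}$ is a graph over $(x_1,\dots,x_{i-1})$. Let $\psi_i$ be its $x_i$-component, with $\psi_1=0$. The function $z_i=x_i-\psi_i$ vanishes on this graph, so $v_{y,w}(z_i)\ge w_i$. Lemma 1(d) gives $v_{z,w}=v_{y,w}$. Hence $d(f;z)\ge h(f)$, and $z$ is adapted. ∎

## 4. Ascending directions in three variables

In Sections 4–6, $n=3$. In this section we study the monomial valuations infinitesimally near a fixed one, $\mu=v_{x,u}$, where $0<u_1\le u_2\le u_3$ are real.

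Grade $S=\mathbb R[x_1,x_2,x_3]$ by $\deg x_i=u_i$. For $0\ne g\in R$, let $\bar g\in S$ be its part of lowest degree. A *frame* is a triple $z$ of homogeneous generators of the algebra $S$ with $\deg z_i=u_i$. A *direction* is a valuation $v_{z,\lambda}$ on $S$, where $z$ is a frame and $\lambda\in\mathbb R^3$. Negative entries of $\lambda$ are allowed.

Every frame $z$ is a coordinate system with $v_{z,u}=\mu$, by Lemma 1(d). Conversely, suppose $v_{y,u}=\mu$. If $g=\sum c_\alpha y^\alpha$, then $\bar g=\sum_{u\cdot\alpha=\mu(g)}c_\alpha\bar y^\alpha$. Taking $g=x_i$ shows that $\bar y$ is a frame. Moreover, for each $g$,
$$v_{y,u+\delta\lambda}(g)=\mu(g)+\delta\,v_{\bar y,\lambda}(\bar g)\qquad\text{for small }\delta>0.\tag{2}$$
If also $v_{y',u}=\mu$, then (2), applied to the coordinate functions, and Lemma 1(b) give
$$v_{\bar y,\lambda}=v_{\bar y',\lambda'}\quad\Longrightarrow\quad v_{y,u+\delta\lambda}=v_{y',u+\delta\lambda'}\quad\text{for small }\delta>0.\tag{3}$$
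By Lemma 1(c), a direction therefore determines the pairs $(u_i,\lambda_i)$ up to order.

Fix real numbers $0<e_1\le e_2\le e_3$, with $e_i=e_j$ whenever $u_i=u_j$. Fix a nonzero vector space $V$ of homogeneous polynomials of degree $e\cdot u$. A direction $\theta=v_{z,\lambda}$ is *ascending* if
$$\theta(V)>e\cdot\lambda.$$
By the previous paragraph, this depends only on $\theta$. Two ascending directions are *linked* if they are joined by a finite sequence of ascending directions in which consecutive terms are monomial in a common frame.

**Proposition 3.** *Any two ascending directions are linked.*

The proof has two cases.

### 4.1. The case $u_3<u_1+u_2$

Here we use the convexity argument familiar from geometric invariant theory [K].

A nonconstant monomial of degree at most $u_3$ is a variable or a power of $x_1$. Since $u_3-u_2<u_1$, the set $\{u_2,u_3\}$ contains at most one integer multiple $ku_1$ of $u_1$. If it contains none, put $k=1$. Let $X=x_1^k$, and let $W$ be the graded vector space spanned by $X,x_2,x_3$.

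If $k=1$, the frames are the homogeneous bases of $W$. If $k\ge2$, then $u_1<u_2$. Up to scalars, the frames are then the triples $(x_1,z_2,z_3)$ such that $(X,z_2,z_3)$ is a homogeneous basis of $W$.

Any homogeneous basis $b$ of $W$, with real weights, defines a monomial valuation $\theta$ on $\mathbb R[W]=\mathbb R[X,x_2,x_3]$. Extend it to $S$ by
$$\theta\Big(\sum_{j=0}^{k-1}x_1^jg_j\Big)=\min_j\Big(\frac jk\,\theta(X)+\theta(g_j)\Big),\qquad g_j\in\mathbb R[W].\tag{4}$$
Among the $b_i$ occurring in the expansion of $X$, choose one of least weight and replace it by $X$, with the same weight. This does not change $\theta$. Hence (4) is a direction. Every direction arises in this way.

Two filtrations of a finite-dimensional vector space are split by a common basis. Apply this to each graded piece of $W$. It shows that two ascending directions $\theta_0,\theta_1$ arise from one homogeneous basis $b$. Interpolate their weights linearly to obtain directions $\theta_s$, $0\le s\le1$.

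For $g\in\mathbb R[W]$, the function $\theta_s(g)$ is concave in $s$. By (4), so is $\theta_s(V)$. Let $e_*$ be the common value of the $e_i$ with $u_i=ku_1$. In a frame $(x_1,z_2,z_3)$ for $\theta_s$, with weights $\lambda_s$, we have
$$e\cdot\lambda_s=\big[e_*\theta_s(X)+e_2\theta_s(z_2)+e_3\theta_s(z_3)\big]-(e_*-e_1/k)\,\theta_s(X).$$
The bracket is a fixed linear combination of the weights of the $b_i$, so it is affine in $s$. Also $e_*\ge e_1/k$. Therefore $\theta_s(V)-e\cdot\lambda_s$ is concave, and every $\theta_s$ is ascending.

Divide $[0,1]$ into finitely many closed intervals on each of which the same $b_i$ can be replaced by $X$. On each interval the $\theta_s$ have a common frame. So $\theta_0$ and $\theta_1$ are linked.

### 4.2. The case $u_3\ge u_1+u_2$

Let $B=\mathbb R[x_1,x_2]$, with fraction field $L$. Up to scalars, the frames are the triples $(z_1,z_2,x_3-\chi)$. Here $(z_1,z_2)$ is a frame of $B$, and $\chi\in B$ is homogeneous of degree $u_3$, possibly zero. The letter $\chi$ always denotes such an element. Every $g\in V$ satisfies
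$$\deg_{x_3}g\le e\cdot u/u_3\le2e_3.\tag{5}$$

For a valuation $\nu$ on $L$ and $r\in\mathbb R$, put
$$[\nu,\chi,r]\Big(\sum_jg_j(x_3-\chi)^j\Big)=\min_j\big(\nu(g_j)+jr\big).$$
Every direction has this form. Suppose $g=b\prod_\alpha(x_3-\alpha)^{m_\alpha}$ over a splitting field, with $b\in B$, and extend $\nu$ to that field. Gauss's lemma gives
$$[\nu,\chi,r](g)=\nu(b)+\sum_\alpha m_\alpha\min\{r,\nu(\alpha-\chi)\}.\tag{6}$$

**Step 1. Ascending directions $[\nu,\chi,r]$ and $[\nu,\chi',r']$ with the same $\nu$ are linked.**

Let $s=\nu(\chi-\chi')$. We have $[\nu,\chi,t]=[\nu,\chi',t]$ for $t\le s$. So the two directions have a common frame unless $r,r'>s$. In that case $\theta=[\nu,\chi,s]$ has a common frame with each of them, and it suffices to show that $\theta$ is ascending.

Let $0\neq g\in V$. The roots with $\nu(\alpha-\chi)>s$ and the roots with $\nu(\alpha-\chi')>s$ form disjoint sets. By (5), one of these sets, say the first, has total multiplicity at most $e_3$. Then (6) gives
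$$\theta(g)-e_3s\ge[\nu,\chi,r](g)-e_3r.$$
So the inequality defining "ascending" holds for $\theta$ at every $g\in V$.

**Step 2. Two easy situations.** Write $0$ for the trivial valuation on $L$.

Suppose every $g\in V$ has $\deg_{x_3}g<e_3$. Then $[0,0,-1]=-\deg_{x_3}$ is ascending. It is monomial in every frame, so we are done.

Suppose all of $V$ is divisible by $(x_3-\chi_0)^m$ with $m>e_3$. Then $[0,\chi_0,1]$ is ascending. Given an ascending direction $[\nu,\chi,r]$, the direction $[\nu,\chi_0,t]$ is ascending for large $t$. It is linked to $[\nu,\chi,r]$ by Step 1, and it has a common frame with $[0,\chi_0,1]$. Again we are done.

From now on assume that neither situation occurs. Then no direction $[0,\chi,r]$ is ascending.

**Step 3. Choice of a polynomial.** We may replace $V$ by the span of its $k$-fold products and $e$ by $ke$, without changing the ascending directions. So assume $e_3\ge1$, and put $m_0=\lfloor e_3\rfloor+1\ge2$. We claim that some $g\in V$ satisfies
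$$\deg_{x_3}g\ge e_3,\qquad g\text{ has no factor }(x_3-\chi)^{m_0}.\tag{7}$$

Suppose not. Choose $g\in V$ with $\deg_{x_3}g\ge e_3$. It has a factor $(x_3-\chi_0)^{m_0}$, and $\chi_0$ is unique by (5). Let $g'\in V$. For all but at most one $t\in\mathbb R$, the polynomial $g+tg'$ has a factor $(x_3-\chi_t)^{m_0}$. Each $\chi_t$ is a root of $g\,\partial_3g'-g'\,\partial_3g$.

If this Wronskian is zero, then $g'/g\in L$. Otherwise $\chi_t=\chi_{t'}$ for some $t\ne t'$. Then $(x_3-\chi_t)^{m_0}$ divides both $g$ and $g'$, so $\chi_t=\chi_0$. In either case $(x_3-\chi_0)^{m_0}$ divides $g'$. This is the second situation of Step 2, a contradiction.

Fix $g\in V$ satisfying (7).

**Step 4. A product formula.** For $0\ne b\in B$, let $\deg b$ be the largest degree of its monomials. For irreducible $q\in B$, taken up to scalars, put $\nu_q=(\deg q)\operatorname{ord}_q$. Put $\nu_\infty=-\deg$. Then
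$$\nu_\infty+\sum_q\nu_q=0\quad\text{on }L^*.\tag{8}$$

Adding a multiple of $u$ to the weights of an ascending direction, or multiplying them by a positive number, gives an ascending direction in the same frame. Since no $[0,\chi,r]$ is ascending, the first two weights can thus be normalized to $(u_1,0)$ or $(0,u_2)$. So every ascending direction is linked to one of the form $\theta=[\nu_p,\chi,r]$, where $p$ belongs to a frame of $B$. Such a direction satisfies
$$\theta(g)-e_3r>A_p,\qquad\text{where }A_p=e_iu_i\text{ if }\deg p=u_i.$$
The next lemma shows that only one $p$ can occur. By Step 1, this completes the proof of Proposition 3.

**Lemma 4.** *Let $p,p'$ be non-proportional, each belonging to some frame of $B$. Let $\theta=[\nu_p,\chi,r]$ and $\theta'=[\nu_{p'},\chi',r']$. Then*
$$\theta(g)-e_3r+\theta'(g)-e_3r'\le A_p+A_{p'}.$$

*Proof.* Put $\Gamma=e_1u_1+e_2u_2$, so that $\deg g=\Gamma+e_3u_3$. If $u_1<u_2$, the only elements of degree $u_1$ are the multiples of $x_1$. Hence in all cases $A_p+A_{p'}\ge\Gamma$.

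Write $g=b\prod(x_3-\alpha)^{m_\alpha}$. We define $\kappa,G,a,l$ as follows.

- If every $m_\alpha\le e_3$, put $\kappa=l=0$ and $G=a=1$.
- Otherwise, by (5), exactly one root has multiplicity $m>e_3$. It is Galois invariant, so it equals $c/a$ with $a,c\in B$ coprime. Put $G=ax_3-c$ and $\kappa=m-e_3$. Then $g=G^mg_1$ with $g_1\in S$, and $l:=\deg_{x_3}g_1<e_3$. The factor $G$ is homogeneous, and $a$ is nonconstant by (7).

Give each root the mass $m'_\alpha=\min(m_\alpha,e_3)$. The total mass lies in $[e_3,2e_3]$. Give an extra symbol $*$ the mass $2e_3-\sum m'_\alpha$. Lay out all these masses as consecutive arcs on a circle of length $2e_3$. Let $\gamma_{\alpha\beta}$ be the length of the set of points of arc $\alpha$ whose antipodes lie in arc $\beta$.

The matrix $\gamma$ is symmetric and nonnegative, and its row sums are the masses. Its diagonal is zero, since no arc is longer than $e_3$. After averaging, it is also Galois invariant.

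For any triple $(\nu,\xi,t)$ with $\xi\in B$, define
$$J(\nu,\xi,t)=[\nu,\xi,t](g)-\kappa[\nu,\xi,t](G)-e_3t.$$
The numbers $s_\alpha=\min\{t,\nu(\alpha-\xi)\}$ satisfy $s_\alpha\le t$ and $s_\alpha+s_\beta\le t+\nu(\alpha-\beta)$. Add these inequalities with weights $\gamma_{\alpha*}$ and $\frac12\gamma_{\alpha\beta}$ respectively. The weights sum to $e_3$, so (6) gives
$$J(\nu,\xi,t)\le\nu(b)-\kappa\nu(a)+\frac12\sum_{\alpha\ne\beta}\gamma_{\alpha\beta}\,\nu(\alpha-\beta),\tag{9}$$
where the sum is over ordered pairs of distinct roots.

Group the pairs into Galois orbits. The right side of (9) becomes a fixed real linear combination of the values of $\nu$ on fixed elements of $L^*$. By (8), its sum over $\nu_\infty$ and all the $\nu_q$ is zero.

At $p$ and $p'$ we apply (9) to the given triples. At infinity we use
$$J(\nu_\infty,0,-u_3)=-\Gamma+\kappa\deg G.$$
At every other $q$ we use
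$$J(\nu_q,0,-\nu_q(a))\ge(e_3-l)\,\nu_q(a).$$
This last inequality is immediate if $\kappa=0$. If $\kappa>0$, it holds because the valuation in question is $0$ on $G$ and at least $-l\nu_q(a)$ on $g_1$. Summing, we obtain
$$\begin{aligned}\theta(g)-e_3r+\theta'(g)-e_3r'\le{}&\Gamma+\kappa\big(\theta(G)+\theta'(G)-\deg G\big)\\&-(e_3-l)\sum_{q\ne p,p'}\nu_q(a).\end{aligned}\tag{10}$$
This proves the lemma if $\kappa=0$.

Let $\kappa>0$. We have $G=a(x_3-\chi)+(a\chi-c)$. The term $a\chi-c$ is nonzero because $a$ is nonconstant and coprime to $c$. Hence
$$\theta(G)\le\nu_p(a\chi-c)\le\deg G,$$
and $\theta(G)\le0$ if $p$ divides $a$. The same holds for $\theta'$ and $p'$. So if $p$ or $p'$ divides $a$, the right side of (10) is at most $\Gamma$, as required.

Suppose neither divides $a$. Then the right side of (10) is at most $\Gamma+\kappa\deg G-(e_3-l)\deg a$. From $\deg g\ge m\deg G+lu_3$ and $\deg G=u_3+\deg a$ we get
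$$\kappa\deg G+lu_3\le\Gamma-e_3\deg a.$$
In particular $\deg a\le\Gamma/e_3\le u_3$. Therefore the right side of (10) is at most
$$2\Gamma-2e_3\deg a.$$

If $p$ and $p'$ both have degree $u_2$, this is at most $2e_2u_2=A_p+A_{p'}$, because $\deg a\ge u_1$. Otherwise one of them is $x_1$. Then $x_1$ does not divide $a$, so $\deg a\ge u_2$, and the bound is at most $\Gamma$. ∎

## 5. Connectedness of superlevel sets

The *apartment* of a coordinate system $y$ is the open simplex
$$\mathcal A_y=\{v_{y,u}:u_i>0,\ |u|=1\}.$$
The terminology follows Lamy and Przytycki [LP], who use an analogous space for tame polynomial automorphisms. Every apartment contains the valuation $o$ with weights $(\frac13,\frac13,\frac13)$.

**Proposition 5.** *Let $0\ne\mathfrak a\subset\mathfrak m$ be an ideal and let $t\in\mathbb R$. Let $\mu_0,\mu_1$ be points of apartments with $\mu_i(\mathfrak a)>t$. Then $\mu_0$ and $\mu_1$ are joined by a path of finitely many segments, each in an apartment, on which $\mu(\mathfrak a)>t$.*

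*Proof.* Replace $\mathfrak a$ by $\mathfrak a+\mathfrak m^N$. This does not increase any value $\mu(\mathfrak a)$, and for large $N$ it leaves $\mu_0(\mathfrak a)$ and $\mu_1(\mathfrak a)$ unchanged. So we may assume $\mathfrak m^N\subset\mathfrak a$.

With $\|\cdot\|$ the Euclidean norm, put
$$H(u)=|u|+\varepsilon\|u\|,\qquad\rho(v_{y,u})=v_{y,u}(\mathfrak a)/H(u).$$
Choose $\varepsilon>0$ so small that $\rho(\mu_0),\rho(\mu_1)>t$. The function $\rho$ is well defined by Lemma 1(c), and it is invariant under scaling of $u$. Define the *level* of a pair of apartments as the supremum of $\rho$ on their intersection. We establish three facts.

**(i) Levels are attained and take only finitely many values.**

If $|u|=1$ and $\rho(v_{y,u})\ge\rho(o)$, then $N\min u_i\ge\rho(o)>0$. So only weights in a fixed compact set $\Delta=\{|u|=1,\ u_i\ge1/M\}$ matter.

The function $u\mapsto v_{y,u}(\mathfrak a)$ is a minimum of forms $u\cdot\alpha$ with $|\alpha|\le N$. There are finitely many such functions.

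By Lemma 1(c),(d), $v_{y,u}$ lies in $\mathcal A_z$ exactly when, for some permutation $\sigma$, we have $v_{y,u}(z_{\sigma(i)})\ge u_i$ for all $i$. This is a closed condition on $u$. On $\Delta$ it depends only on which monomials $y^\alpha$ with $|\alpha|<M$ occur in each $z_j$. So only finitely many subsets of $\Delta$ arise, and (i) follows.

**(ii) On each apartment, $\rho$ has a unique maximum point.**

The maximum $c>0$ is attained in $\Delta$. The function $v_{y,u}(\mathfrak a)-cH(u)$ is nonpositive and strictly concave on $\{|u|=1\}$, so it vanishes at only one point.

Call a finite sequence of at least two apartments a *chain*. Its *levels* are the levels of its consecutive pairs.

**(iii) Suppose $\mu\in\mathcal A\cap\mathcal A'$, and both apartments contain points with $\rho>c:=\rho(\mu)$. Then there is a chain from $\mathcal A$ to $\mathcal A'$ with all levels greater than $c$.**

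Order the coordinates of both apartments so that the weights $u$ of $\mu$ are nondecreasing, and use Section 4 at $\mu$. Let $V$ be the space of components of degree $\mu(\mathfrak a)$ of elements of $\mathfrak a$. Let
$$e=c\nabla H(u),\qquad e_i=c(1+\varepsilon u_i/\|u\|).$$
Then $e\cdot u=\mu(\mathfrak a)$, and the hypotheses of Section 4 hold. If $\mu=v_{y,u}$, then (2), applied to generators of $\mathfrak a$, gives
$$v_{y,u+\delta\lambda}(\mathfrak a)-cH(u+\delta\lambda)=\delta\big(v_{\bar y,\lambda}(V)-e\cdot\lambda\big)+O(\delta^2)\qquad(\delta\downarrow0).\tag{11}$$
The left side is concave in $\delta$. Hence the frames associated with $\mathcal A$ and $\mathcal A'$ each carry an ascending direction.

By Proposition 3, these two frames are joined by a sequence of frames in which consecutive terms share an ascending direction. By (3) and (11), the corresponding consecutive apartments share a point with $\rho>c$. This proves (iii).

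**Conclusion.** Consider chains $\mathcal A_0,\dots,\mathcal A_k$ with $\mu_0\in\mathcal A_0$ and $\mu_1\in\mathcal A_k$. By (i), we can choose one whose least level $c$ is as large as possible. Subject to this, choose it with as few pairs of level $c$ as possible.

Suppose $c<\min(\rho(\mu_0),\rho(\mu_1))$. Let $(\mathcal A_i,\mathcal A_{i+1})$ be the first pair of level $c$, with the level attained at $\mu$. Then $\max_{\mathcal A_i}\rho>c$. Let $j>i$ be the first index with $\max_{\mathcal A_j}\rho>c$.

Each apartment strictly between $\mathcal A_i$ and $\mathcal A_j$ has maximum $c$. By (ii) this maximum is attained at a single point, which must lie in both neighbouring apartments. By induction this point is $\mu$, so $\mu\in\mathcal A_j$. By (iii), we can replace the part of the chain from $\mathcal A_i$ to $\mathcal A_j$ by one whose levels all exceed $c$. This contradicts the choice of the chain.

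Thus all levels exceed $t$, and consecutive apartments share a point with $\mu(\mathfrak a)\ge\rho(\mu)>t$. Join $\mu_0$, these points and $\mu_1$ by segments. Concavity of $\mu(\mathfrak a)$ on each apartment finishes the proof. ∎

## 6. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Normalize $|w|=1$, and put
$$v=v_{x,w},\qquad t=\sup\{d(f_w\circ\Phi):\Phi\text{ is }w\text{-homogeneous}\}.$$
Then $v(f)\le t\le h(f_w)$. It suffices to prove $h(f)\le t$, since the same inequality applied to $f_w$ gives $h(f_w)=t$. Suppose instead that $t<T<h(f)$ for some rational $T$. Let $\eta>0$ be small.

**Step 1. There is a point $\mu$ of some apartment with**
$$\mu(x_i)\ge(1-\eta)w_i\quad(i=1,2,3),\qquad\mu(f)>(1-\eta)v(f)+\eta T-\eta^2.\tag{12}$$

Put $s=T-v(f)>0$, and define
$$\tau(\mu)=\min_{w_i>0}\mu(x_i)/w_i,\qquad F(\mu)=\mu(f)+s\,\tau(\mu).$$
For a sufficiently divisible integer $k$, we have $kF(\mu)=\mu(\mathfrak a)$, where $\mathfrak a=f^k\cdot(x_i^{ks/w_i}:w_i>0)$.

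Since $F(v)=T$ and $\tau(v)=1$, there is $\mu_0\in\mathcal A_x$ with $F(\mu_0)>T-\eta^2$ and $\tau(\mu_0)>1-\eta$. Since $h(f)>T$, some apartment contains a point $\mu_1$ with $F(\mu_1)\ge\mu_1(f)>T$.

If $\tau(\mu_1)\ge1-\eta$, take $\mu=\mu_1$. Otherwise use Proposition 5 to join $\mu_0$ to $\mu_1$ by a path on which $F>T-\eta^2$. The function $\tau$ is continuous along this path, and a point with $\tau=1-\eta$ satisfies (12).

**Step 2. A small increase of $\mu$ is monomial in the same coordinates as $v$.**

Write $\mu=v_{y,u}$. By Lemma 1(c) and (12), after renumbering $y$ we have
$$u=(1-\eta)w+\eta z,\qquad z\ge0,\quad|z|=1.$$
Put $z'_j=z_j$ if $w_j=0$, and $z'_j=0$ otherwise.

Write $x_i=P_i(y)+Q_i(y)$, where $Q_i$ consists of the terms of $w$-degree less than $w_i$. There are constants $c,C>0$, depending only on $w$, such that every exponent $\alpha$ of $Q_i$ satisfies
$$w\cdot\alpha\le w_i-c,\qquad\sum_{w_j>0}\alpha_j\le C.$$
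Such an exponent also satisfies $u\cdot\alpha\ge(1-\eta)w_i$, by (12). For small $\eta$ it follows that
$$\eta\,z'\cdot\alpha\ge(1-\eta)c-\eta C\ge c/2.\tag{13}$$
In particular $Q$ has no linear terms, so $P$ is invertible.

Define coordinates $y'$ by $x=P(y')$. Lemma 1(d) gives $v_{y',w}=v$. Consequently every monomial of $(P^{-1})_j$ has $w$-degree at least $w_j$.

Let $K=4/c$ and assume $K\eta\le1$. Put $\tilde u=u+K\eta^2z'$ and $\tilde\mu=v_{y,\tilde u}$. Using (13) for the second inequality, we have
$$\tilde\mu(P_i)\ge(1-\eta)w_i,\qquad\tilde\mu(Q_i)\ge(1-\eta)w_i+2\eta.$$
Every term in the expansion of $y'_j-y_j=(P^{-1})_j(P+Q)-(P^{-1})_j(P)$ contains a factor $Q_i$. Therefore
$$\tilde\mu(y'_j-y_j)\ge(1-\eta)w_j+2\eta\ge\tilde u_j.$$
By Lemma 1(d), $\tilde\mu=v_{y',\tilde u}$.

**Step 3. The contradiction.**

Let $\Phi_i$ be the part of $P_i$ of $w$-degree exactly $w_i$. The linear part of $P$ is invertible and block triangular, and the linear part of $\Phi$ is its block diagonal. So $\Phi$ is a $w$-homogeneous coordinate change, and $(f\circ P)_w=f_w\circ\Phi$.

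Write $\tilde u=(1-\eta)w+\eta\tilde z$, where $\tilde z\ge0$ and $|\tilde z|\le1+K\eta$. By Lemma 1(a), some exponent $\alpha$ of $f_w\circ\Phi$ satisfies $\tilde z\cdot\alpha\le t|\tilde z|$. This exponent lies in $\operatorname{supp}_{y'}f$ and has $w\cdot\alpha=v(f)$. Hence
$$\mu(f)\le\tilde\mu(f)=v_{y',\tilde u}(f)\le(1-\eta)v(f)+\eta t(1+K\eta).$$
Comparison with (12) gives $T-\eta<t(1+K\eta)$. This is false for small $\eta$. ∎

*Proof of Corollary C.* We have $f_w=f_p$ and $d(f_p)=d$. Condition 2 clearly implies 3. By Theorem B, condition 3 implies 1 and 2.

Assume 1, and let $\Phi$ be $w$-homogeneous. The point $O=(d,d,d)$ lies in $\mathcal N(f\circ\Phi)$, on the face where $w$ is minimal. Since $(f\circ\Phi)_w=f_p\circ\Phi$, that face lies in $\mathcal N(f_p\circ\Phi)$. This proves 3.

Now let the principal face be a vertex or a compact edge. Choose $w>0$ rational and generic in its normal cone, so that a monomial $x^\alpha$ has $w$-degree $w_i$ only if the exponent of $x^\alpha/x_i$ is parallel to the face. Locally this excludes finitely many proper linear subspaces of weights.

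If all $w$-homogeneous changes are diagonal, then 3 holds. This covers the case of a vertex. It also covers every edge that is not parallel to a vector $(a,b,-1)$ with $a,b\in\mathbb N$, up to renumbering. For such an edge, $f_p$ has no factor of the stated form.

For the remaining edges put $M=x_1^ax_2^b$. Over $\mathbb C$, the polynomial $f_p$ is a monomial in $x_1,x_2$ times a product of factors $x_3-cM$. Its $x_3$-degree exceeds $d$, and each variable divides it to order less than $d$.

If $a+b\ge2$, the $w$-homogeneous changes are, up to scaling, the real shears $y_3=x_3-cM$. After such a shear the support lies on the same line through $O$. Its largest $y_3$-exponent is unchanged, and its smallest is the multiplicity $m$ of $x_3-cM$. So $O$ leaves the Newton polyhedron exactly when $m>d$.

If $a+b=1$, say $M=x_1$, then $f_p$ is $x_2^d$ times a binary form of degree $2d$ in $x_1,x_3$. Up to scaling, the changes are the linear changes of these two variables. The point $O$ leaves the Newton polyhedron exactly when one of the new variables divides the form to order greater than $d$. ∎

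For example, the coordinates are adapted to every $f$ with principal part $(x_1x_2-x_3^r)^m$, $r\ge2$. This holds although $f_p$ vanishes along a surface to order $m$, which exceeds $d=mr/(r+1)$.

## 7. Proof of Proposition D

We recall a standard fact: if $|g|^{-\delta}$ is integrable near $0$, then $\delta h(g)\le1$. Indeed, take smooth coordinates $y$ and a weight $w>0$ with $|w|=1$. The box $\{|y_i|\le r^{w_i}\}$ has volume $2^nr$, and $|g|\le Cr^{v_{y,w}(g)}$ on it. Letting $r\to0$ gives $\delta v_{y,w}(g)\le1$. Now use Lemma 1(a) and continuity in $w$.

For $n\ge4$, let
$$q=x_1^2+x_2^2+x_3^2,\qquad f=(x_4+q)^3\,x_4^2x_5^2\cdots x_n^2.$$
The exponents of the three monomials $x_i^6x_4^2\cdots x_n^2$, $i=1,2,3$, span a triangular face of $\mathcal N(f)$ with barycentre $(2,\dots,2)$. Hence $d(f)=2$ and $f_p=q^3x_4^2\cdots x_n^2$.

The function $|f_p|^{-\delta}$ is locally integrable for every $\delta<1/2$. So $h(f_p)=2$, and $x$ is adapted to $f_p$. On the other hand, replacing $x_4$ by $y_4=x_4+q$ makes $f$ divisible by $y_4^3$. Hence $h(f)\ge3$. ∎
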